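\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\title{Critical points of $p$-harmonic functions for $p<2$:\\
a threshold at dimension eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kauranen and Siltakoski constructed homogeneous $p$-harmonic functions
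with an isolated critical point whose natural gradient is not Lipschitz,
for $n\ge3$ and $p<2$ sufficiently close to $2$. We prove that such
functions exist for every $p\in(1,2)$ if and only if $n\ge8$. For $n\ge8$
we construct examples of degree between $2$ and $1+2/p$. For $n\le7$ we
prove, with no symmetry assumption, that the gradient of a $p$-harmonic
function vanishes to order at least $\gamma(n)/(p-1)$ at every critical
point. This rate is sharp up to the constant. Hence, for $n\le7$ and any
$m$, all $p$-harmonic functions are of class $C^m$ once $p$ is close to
$1$, and the scalar Balci--Diening--Weimar conjecture holds near $p=1$.
\end{abstract}

\section{Introduction}

Let $u$ be a scalar $p$-harmonic function in a domain of $\R^n$, $n\ge2$.
We write
\[
 X=|\nabla u|^{p-2}\nabla u,\qquad V=|\nabla u|^{\frac{p-2}2}\nabla u,\qquad
 \cE(B)=\Big(\frac1{|B|}\int_B|V-V_B|^2\Big)^{1/2},
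\]
where $V_B$ is the mean of $V$ over the ball $B$. The equation is
$\diver X=0$. Balci, Diening and Weimar \cite[Conjecture 2.28]{BDW}
conjectured that
\begin{equation}\label{eq:BDW}
 V\in C^1\qquad\text{and}\qquad
 \cE(B_{\tau r}(x))\le C\tau\,\cE(B_r(x))\quad(0<\tau\le1).
\end{equation}

\subsection*{Previous results}

In the plane, Iwaniec and Manfredi \cite{IM} found the optimal regularity;
see \cite{MSTU} for a priori estimates. It is determined by a homogeneous
solution of degree
\begin{equation}\label{eq:planar}
 1+\frac{p+\sqrt{p^2+12p-12}}{6(p-1)} .
\end{equation}
For $p>2$, Oh \cite{Oh} proved \eqref{eq:BDW} when $n=2$, when $p$ is
close to $2$, and, using \cite{MWZ}, when $p$ is large.

For $1<p<2$ and $n\ge3$, Balci, Behn, Diening and Storn \cite{BBDS}
disproved the vector-valued conjecture. In the scalar case, Kauranen and
Siltakoski \cite{KS} constructed, for all $n$ and $p$, an axially symmetric
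entire solution of some degree $k>1$ whose only critical point is the
origin. Related constructions appear in \cite{Kr,To,Tk,ACP}. By
differentiating $k$ at $p=2$, they showed that both assertions in
\eqref{eq:BDW} fail for $n\ge3$ and $2-\delta_n<p<2$, with an unspecified
$\delta_n>0$.

To our knowledge, for $n\ge3$ the scalar conjecture was undecided for all
other $p<2$. Near $p=1$ the best known H\"older regularity was the
classical $C^{1,a}$ estimate with some $a(n,p)\in(0,1)$ \cite{DiB,Le}, with
the corresponding Liouville theorem \cite{KSZ}.

\subsection*{New results}

\begin{theorem}\label{thm:A}
Let $n\ge8$ and $1<p<2$. There is a $p$-harmonic function $u\in C^2(\R^n)$,
homogeneous of degree $k$ with
\[
 2<k<1+\frac2p,
\]
whose only critical point is the origin. It satisfies
$c|x|^\beta\le|V|\le C|x|^\beta$ with $\beta=p(k-1)/2<1$. Both assertions
in \eqref{eq:BDW} fail for $u$, and $u\notin C^{2,1}_{\rm loc}$.

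The same holds for $n=6$ and $(\sqrt{73}-1)/6\le p<2$, and for $n=4$ and
$(\sqrt{73}+1)/6\le p<2$.
\end{theorem}

By adding dummy variables, \eqref{eq:BDW} fails for $1.26\le p<2$ whenever
$n\ge6$, and for $1.6\le p<2$ whenever $n\ge4$. Our main result shows that
below dimension eight no counterexample of any kind exists near $p=1$.

\begin{theorem}\label{thm:B}
Let $2\le n\le7$. There is $\gamma=\gamma(n)>0$ such that the following
statements hold for every $1<p\le2$, with $\alpha=\gamma/(p-1)$.
\begin{enumerate}
\item[\rm(i)] If $u$ is $p$-harmonic in $B_R$ and $\nabla u(0)=0$, then
\[
 \sup_{B_r}|\nabla u|^{p-1}\le2\Big(\frac rR\Big)^{\gamma}
 \sup_{B_R}|\nabla u|^{p-1}\qquad(0<r\le R).
\]
\item[\rm(ii)] If $u$ is $p$-harmonic in $B_2$ and $|\nabla u|\le1$, then
for every integer $m\ge1$
\begin{equation}\label{eq:pointwise}
 |D^{m+1}u|\le C(n,p,m)\,|\nabla u|^{1-m/\alpha}
 \qquad\text{in }B_1\cap\{\nabla u\ne0\}.
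\end{equation}
If $m<\alpha$, every $p$-harmonic function is of class $C^{m+1}$.
\item[\rm(iii)] An entire $p$-harmonic function with
$\liminf_{R\to\infty}R^{-1-\alpha}\osc_{B_R}u=0$ is affine.
\item[\rm(iv)] If $\alpha>2/p$, in particular if $p\le1+\gamma/2$, then
\eqref{eq:BDW} holds for every $p$-harmonic function and every ball
compactly contained in its domain, with $C=C(n,p)$.
\end{enumerate}
\end{theorem}

The two theorems and the planar solution of degree \eqref{eq:planar} give
the following dichotomy.

\begin{corollary}
The scalar conjecture \eqref{eq:BDW} fails for every $p\in(1,2)$ if
$n\ge8$, and holds for all $p$ close to $1$ if $n\le7$. Let $\kappa_n(p)$
be the infimum of the degrees of nonaffine homogeneous entire $p$-harmonic
functions in $\R^n$. Then, for $1<p<2$,
\[
 1+\frac{\gamma}{p-1}\le\kappa_n(p)\le1+\frac1{p-1}\quad(2\le n\le7),
 \qquad \kappa_n(p)<1+\frac2p<3\quad(n\ge8).
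\]
\end{corollary}

One ingredient holds in every dimension. Its point is that the smallness
threshold does not depend on $p$.

\begin{theorem}\label{thm:C}
For $n\ge2$ and $\omega>0$ there is $\delta=\delta(n,\omega)>0$ with the
following property. Let $1<p\le2$, let $u$ be $p$-harmonic in $B_1$ with
$|\nabla u|\le1$, and let $e$ be a unit vector. If
$\int_{B_1}|X-e|\le\delta$, then $|X-e|\le\omega$ in $B_{1/2}$.
\end{theorem}

The constant $\gamma$ comes from a compactness argument and is not
explicit. For $3\le n\le7$ we do not determine the exact set of $p\in(1,2)$
for which \eqref{eq:BDW} holds.

\subsection*{Method}

Theorem \ref{thm:A} uses the phase and amplitude method of \cite{KS}, with
axial symmetry replaced by the symmetry of the Simons cone \cite{Si,BDG}.
The degree is estimated by an explicit comparison function, in the spirit
of the subcalibration in \cite{DP}.

For Theorem \ref{thm:B} we let $p\to1$. The connection of this limit with
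minimal surfaces is well known \cite{Ju}, and measuring $u$ through its
$(p-1)$-th power is suggested by R.~Moser's work \cite{Mo}. If $\sup|X|$
does not decay from one scale to a much smaller one, some level sets
converge to an entire area-minimizing boundary, which is a hyperplane when
$n\le7$. One flat level set is not enough. The main step is to produce from
it a dense family of parallel ones, which forces $X$ to converge to a
constant. Theorem \ref{thm:C} then excludes critical points.

\section{Preliminaries}

From now on $1<p\le2$ and $\eps=p-1$, so that $|X|=|\nabla u|^\eps$. We use
the following known facts about a $p$-harmonic function $u$.

\begin{enumerate}
\item[(P1)] The function $u$ is $C^1$, and smooth where $\nabla u\ne0$.
Moreover \cite{DiB,Le},
\[
 \|\nabla u\|_{C^{0,a}(B_{1/2})}\le C\|\nabla u\|_{L^p(B_1)},
\]
where $a>0$ and $C$ depend on $n,p$ and are uniform for $p$ in compact
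subsets of $(1,2]$. By scaling, an entire solution with bounded gradient is
affine.

\item[(P2)] If $v>0$ is $p$-harmonic in $B_r(x)$, then
$\eps|\nabla v(x)|\le C(n)v(x)/r$ \cite[Theorem 1.1]{KN}. Hence
$\eps|\nabla u(x)|\le C(n)r^{-1}\osc_{B_r(x)}u$.

\item[(P3)] Let $\Phi'(\rho)=\rho^{-(n-1)/\eps}$. Then
$\max_{\overline B_\rho(z)}u$ is a convex function of $\Phi(\rho)$. This is
the comparison principle on annuli, since $\Phi(|x-z|)$ is $p$-harmonic for
$x\ne z$.
\end{enumerate}

We also need a local bound with a constant independent of $p$.

\begin{lemma}\label{lem:sup}
If $u$ is $p$-harmonic in $B_{2r}$ and $t\in\R$, then
\[
 \sup_{B_r}(u-t)_+^{2\eps}\le C(n)\,r^{-n}\int_{B_{2r}}(u-t)_+^{2\eps}.
\]
\end{lemma}

\begin{proof}
Let $w=(u-t)_++\tau$ with $\tau>0$, let $q\ge2\eps$, and let
$0\le\eta\le1$ be a cutoff. Testing with
$(w^{q-\eps}-\tau^{q-\eps})\eta^p$ and using H\"older's inequality gives
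\[
 \|\eta\nabla w^{q/p}\|_p\le\frac q{q-\eps}\|w^{q/p}\nabla\eta\|_p
 \le2\|w^{q/p}\nabla\eta\|_p .
\]
The $W^{1,1}$ Sobolev inequality applied to $(\eta w^{q/p})^p$ yields
\[
 \|\eta^pw^q\|_{n/(n-1)}\le C(n)\|\nabla\eta\|_\infty\int_{\spt\eta}w^q .
\]
Iterate with $q=2\eps(\frac n{n-1})^i$, $i\ge0$. This is Moser's iteration
for the function $w^{2\eps}$, with constants depending only on $n$. Finally
let $\tau\to0$.
\end{proof}

\section{The examples: proof of Theorem \ref{thm:A}}

Let $n\ge4$, $1<p<2$, $n_1=\lfloor n/2\rfloor$ and $n_2=n-n_1$. For
$x=(y,z)\in\R^{n_1}\times\R^{n_2}$ write $|y|=r\cos\theta$ and
$|z|=r\sin\theta$ with $0\le\theta\le\pi/2$. For $u=r^kf(\theta)$ put
\[
 Q=k^2f^2+f'^2,\qquad\mu(\theta)=(n_2-1)\cot\theta-(n_1-1)\tan\theta .
\]
Then $|\nabla u|^2=r^{2k-2}Q$. Where $Q>0$ and $0<\theta<\pi/2$,
\begin{align*}
 r^{2-k}\Delta u&=f''+k^2f+\mu f'+k(n-2)f,\\
 r^{2-k}\frac{D^2u\,\nabla u\cdot\nabla u}{|\nabla u|^2}
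 &=k(k-1)f+\frac{f'^2}Q(f''+k^2f).
\end{align*}
Thus the $p$-Laplace equation is $N_k[f]=0$, where
\[
 N_k[f]=\Big(\eps+(2-p)\frac{k^2f^2}Q\Big)(f''+k^2f)+\mu f'
 +k\big(n-2-(2-p)(k-1)\big)f .
\]
If $Q>0$, write $f=\rho\cos\psi$ and $f'=-k\rho\sin\psi$ with $\rho>0$. We
call $\psi$ the phase of $f$. Since $k-\psi'=kf(f''+k^2f)/Q$, we obtain
\begin{equation}\label{eq:phase}
 \frac{kfN_k[f]}Q=D(\psi)\big(F_k(\theta,\psi)-\psi'\big),
\end{equation}
where
\[
 D(\psi)=\eps+(2-p)\cos^2\psi,\qquad
 F_k(\theta,\psi)=
 \frac{\eps k+(n-p)\cos^2\psi-\mu(\theta)\sin\psi\cos\psi}{D(\psi)} .
\]

\medskip\noindent\emph{Step 1: a comparison function.} Let
\[
 g=\cos2\theta+c,\qquad c=\frac{n_2-n_1}{n-2+2\eps}\in[0,1).
\]
Then $g''+k^2g=(k^2-4)g+4c$ and $\mu g'=-2(n-2)g-4\eps c$. Hence
$N_k[g]=g\,\Gamma_k$, where
\begin{gather*}
 \Gamma_k=\eps(k^2-4)+(n-2)(k-2)-(2-p)k(k-1)+(2-p)k^2\frac YQ,\\
 Y=(k^2-4)g^2+4cg,\qquad Q=(k^2-4)g^2+8cg+4(1-c^2).
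\end{gather*}
Here $Q>0$, because $g$ and $g'$ have no common zero. For $k=2$,
\[
 \Gamma_2=-8(2-p)(1-c^2)/Q<0 .
\]
For $k=k_*:=1+2/p$ we have $2-p=p(k-2)$ and $p(k-1)=2$, which give
\begin{equation}\label{eq:eight}
 \Gamma_{k_*}=(k_*-2)\Big(n-8+3\eps k_*+pk_*^2\frac YQ\Big).
\end{equation}
We claim that $\Gamma_{k_*}>0$ wherever $g\ne0$, in all cases of the
theorem.

If $n$ is even, then $c=0$ and $Y>0$ wherever $g\ne0$. So it suffices that
$3(p-1)(p+2)\ge(8-n)p$. This always holds for $n\ge8$, and gives the stated
ranges for $n=4,6$.

If $n\ge9$ is odd, then $0<c\le1/7$. Also $pk_*^2=(p+2)^2/p\le9$. For
$p\le3/2$ we have $k_*^2-4\ge1$, so
\[
 9Y+Q\ge10g^2+44cg+4(1-c^2)\ge4-53c^2>0 .
\]
The bracket in \eqref{eq:eight} then exceeds $n-9\ge0$. For $p\ge3/2$ we
use $g\ge c-1$ to get
\[
 6Y+Q\ge32cg+4(1-c^2)\ge4(1-c)(1-7c)\ge0 .
\]
The bracket is then at least $1+3-\frac32$. This proves the claim.

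\medskip\noindent\emph{Step 2: shooting.} Let $k\in[2,k_*]$. Near
$\theta=0$ we have
\[
 F_k(\theta,\theta\zeta)=\eps k+n-p-(n_2-1)\zeta+\theta G(\theta,\zeta,k)
\]
with $G$ smooth. Hence $\psi=\theta\zeta(\theta)$ solves
$\psi'=F_k(\theta,\psi)$ if
\[
 \zeta(\theta)=\frac{\eps k+n-p}{n_2}
 +\theta\int_0^1s^{n_2}G(s\theta,\zeta(s\theta),k)\,ds .
\]
On a short interval the right side is a contraction of the unit ball, in
the supremum norm, about the constant term, uniformly in $k$. On compact
subintervals of $(0,\pi/2)$, $F_k$ is bounded and Lipschitz in $\psi$. We
obtain a solution $\psi_-\in C^1([0,\pi/2))$ with $\psi_-(0)=0$, depending
continuously on $k$. The substitution
\begin{equation}\label{eq:sym}
 \theta\mapsto\tfrac\pi2-\theta,\qquad\psi\mapsto\pi-\psi,\qquad
 n_1\leftrightarrow n_2
\end{equation}
preserves the equation. So there is likewise a solution
$\psi_+\in C^1((0,\pi/2])$ with $\psi_+(\pi/2)=\pi$.

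Let $k\in\{2,k_*\}$, and let $\varphi$ be the phase of $g$ with
$\varphi(0)=0$. Since $g'<0$ in $(0,\pi/2)$ and $g(\pi/2)<0$, we have
$\varphi(\pi/2)=\pi$. By \eqref{eq:phase} and Step 1, the function
$b=F_k(\theta,\varphi)-\varphi'$ is negative for $k=2$ and positive for
$k=k_*$, except at the zero of $g$. The difference $d=\psi_--\varphi$
satisfies
\[
 d'=Ad+b,\qquad d(0)=0,\qquad
 A=\int_0^1\partial_\psi F_k(\theta,\varphi+sd)\,ds .
\]
Since $\mu\to+\infty$ and $\varphi,d\to0$ as $\theta\to0$, we have $A\le0$
near $0$. Letting $t\to0$ in
\[
 d(\pi/4)=d(t)\,e^{\int_t^{\pi/4}A}
 +\int_t^{\pi/4}b(s)\,e^{\int_s^{\pi/4}A}\,ds
\]
shows that $d(\pi/4)$ is nonzero and has the sign of $b$. By
\eqref{eq:sym}, the same is true of $(\varphi-\psi_+)(\pi/4)$.

Thus $(\psi_--\psi_+)(\pi/4)$ is negative for $k=2$ and positive for
$k=k_*$. It vanishes for some $k\in(2,k_*)$. For this $k$ we have a
solution $\psi\in C^1([0,\pi/2])$ with $\psi(0)=0$ and $\psi(\pi/2)=\pi$.

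\medskip\noindent\emph{Step 3: the solution.} Define $\rho>0$ by
$\rho(0)=1$ and
\[
 \frac{\rho'}\rho=\frac{\sin\psi}{D(\psi)}
 \Big(\big(n-p-(2-p)k\big)\cos\psi-\mu\sin\psi\Big).
\]
The right side is continuous on $[0,\pi/2]$, and
$\rho'\cos\psi=\rho(\psi'-k)\sin\psi$. So $f=\rho\cos\psi$ satisfies
$f'=-k\rho\sin\psi$. In particular $f\in C^2$, $f'(0)=f'(\pi/2)=0$, and the
zeros of $f$ are isolated. By \eqref{eq:phase}, $N_k[f]=0$.

The function $u=r^kf(\theta)$ is in $C^1(\R^n)$, with
$|\nabla u|=k\rho\,r^{k-1}$. The continuous field $X$ is divergence free
outside $\{y=0\}\cup\{z=0\}$. These subspaces have codimension at least
two, so a cutoff argument gives $\diver X=0$ in $\R^n$. By (P1), $u$ is
smooth away from the origin. Its Hessian is homogeneous of degree
$k-2\in(0,1)$ and not identically zero. So $u$ is $C^2$ but not
$C^{2,1}_{\rm loc}$.

Finally, $V$ is homogeneous of degree $\beta\in(0,1)$ and
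$|V|=(k\rho)^{p/2}r^\beta$. Hence $V$ is not Lipschitz at $0$, and
$\cE(B_\tau)=\tau^\beta\cE(B_1)$ with $\cE(B_1)>0$. \qed

\section{Proof of Theorem \ref{thm:C}}

We use a De Giorgi iteration. The linearized equation loses ellipticity as
$\eps\to0$, so we do not estimate the full gradient of a truncation of
$u_\xi=\xi\cdot\nabla u$. We estimate only its derivative in the direction
$\xi$, on average over $\xi$.

Fix $\sigma\in(0,1/4]$. In this section $c$ and $C$ depend only on $n$ and
$\sigma$. For $i=0,1,\dots,\infty$ put
\begin{gather*}
 \rho_i=1-\sigma-\sigma^2(1-2^{-i})>\tfrac12,\qquad
 \kappa_i=\sigma\rho_i^{1/\eps},\\
 S_i=\{x\in B_{\rho_i}:u_e-\rho_i|\nabla u|<\kappa_i\}.
\end{gather*}
We shall prove
\begin{equation}\label{eq:DG}
 |S_{i+1}|\le C^{i+1}|S_i|^{\frac n{n-1}} .
\end{equation}

Fix $i$, and let $h=\rho_i-\rho_{i+1}=\sigma^22^{-i-1}$. Choose
$\eta\in C_c^\infty(B_{\rho_i})$ with $0\le\eta\le1$, $\eta=1$ on
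$B_{\rho_{i+1}}$, and $|\nabla\eta|^2+|D^2\eta|\le Ch^{-2}$. Since
$\log(\kappa_i/\kappa_{i+1})\ge h/\eps$, there is a smooth nonincreasing
function $\psi$ with
\[
 \psi=1\text{ on }(-\infty,\kappa_{i+1}],\qquad
 \psi=0\text{ on }[\kappa_i,\infty),\qquad |t\psi'(t)|\le2\eps/h .
\]
For $\xi$ in the ball $\Xi=B_{\rho_i}(e)$ put $f_\xi=\eta^2\psi(u_\xi)$.
This function is smooth, because $\psi(u_\xi)=1$ near the critical set.
Since $u_\xi\ge u_e-\rho_i|\nabla u|$, both $\psi(u_\xi)$ and
$\psi'(u_\xi)$ vanish on $B_{\rho_i}\setminus S_i$.

\medskip\noindent\emph{Step 1: a directional estimate.} Where
$\nabla u\ne0$, let $\nu=\nabla u/|\nabla u|$ and
\[
 \cA=|\nabla u|^{\eps-1}\big(\mathrm{Id}-(1-\eps)\nu\otimes\nu\big).
\]
This matrix is positive definite, and $\partial_\xi X=\cA\nabla u_\xi$.
With all integrands taken to be zero on the critical set, define
\begin{gather*}
 I_\xi=\int\eta^2|\psi'(u_\xi)|\,\cA\nabla u_\xi\cdot\nabla u_\xi,\qquad
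 J_\xi=\int\eta\,|\psi'(u_\xi)|\,|u_{\xi\xi}|,\\
 T_\xi=\int_{S_i}|\psi'(u_\xi)|\,\cA^{-1}\xi\cdot\xi .
\end{gather*}
Testing the equation with $\partial_\xi f_\xi$ gives
\[
 0=\int X\cdot\partial_\xi\big(\eta^2\psi'(u_\xi)\nabla u_\xi\big)
 +\int X\cdot\partial_\xi\big(\psi(u_\xi)\nabla\eta^2\big).
\]
The field $\eta^2\psi'(u_\xi)\nabla u_\xi$ has compact support in
$\{\nabla u\ne0\}$, so integration by parts shows that the first integral
is $I_\xi$. As $|X|\le1$ and $|\xi|\le2$, we get
\[
 I_\xi\le Ch^{-1}J_\xi+Ch^{-2}|S_i| .
\]
The Cauchy--Schwarz inequality gives $J_\xi^2\le I_\xi T_\xi$. Therefore
\begin{equation}\label{eq:J}
 J_\xi\le Ch^{-1}(T_\xi+|S_i|).
\end{equation}

\medskip\noindent\emph{Step 2: averaging in $\xi$.} Where
$\psi'(u_\xi)\ne0$ we have $|\nabla u|\ge\kappa_{i+1}/2$, and hence
$|X|\ge(\sigma/2)^\eps\rho_{i+1}\ge\sigma/4$. Thus
\[
 |\psi'(u_\xi)|\,\cA^{-1}\xi\cdot\xi
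 \le\frac{|\psi'(u_\xi)|}{|X|}
 \Big(|\nabla u||\xi|^2+\frac{u_\xi\,(\xi\cdot\nu)}\eps\Big)
 \le C|\nabla u|\,|\psi'(\xi\cdot\nabla u)|+\frac Ch .
\]
For fixed $x$, the integral of
$\xi\mapsto|\nabla u||\psi'(\xi\cdot\nabla u)|$ over any line parallel to
$\nu$ equals $1$. Hence $\int_\Xi T_\xi\,d\xi\le Ch^{-1}|S_i|$. Since
$\|\partial_\xi f_\xi\|_1\le J_\xi+Ch^{-1}|S_i|$, \eqref{eq:J} gives
\begin{equation}\label{eq:avg}
 \int_\Xi\|\partial_\xi f_\xi\|_1\,d\xi\le Ch^{-2}|S_i| .
\end{equation}

\medskip\noindent\emph{Step 3: proof of \eqref{eq:DG}.} For
$\xi_1,\dots,\xi_n\in\Xi$ we have
\begin{equation}\label{eq:LW}
 |\det(\xi_1,\dots,\xi_n)|^{\frac1{n-1}}
 \int\prod_{l=1}^nf_{\xi_l}^{\frac1{n-1}}\,dx
 \le\prod_{l=1}^n\|\partial_{\xi_l}f_{\xi_l}\|_1^{\frac1{n-1}} .
\end{equation}
Indeed, if the vectors are independent, use coordinates $x=\sum y_l\xi_l$,
bound $f_{\xi_l}$ by $\int|\partial_{y_l}f_{\xi_l}|\,dy_l$, and apply the
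Loomis--Whitney inequality as in Gagliardo's proof of the Sobolev
inequality.

Integrate \eqref{eq:LW} over $\Xi^n$. By H\"older's inequality and
\eqref{eq:avg}, the right side becomes at most
$C(h^{-2}|S_i|)^{n/(n-1)}$.

For the left side, fix $x\in S_{i+1}$, and let $\nu$ be any unit vector if
$\nabla u(x)=0$. The ball $\Xi_x=B_{h/2}(e-(\rho_i-h/2)\nu)$ lies in $\Xi$.
For $\xi\in\Xi_x$ we have $u_\xi\le u_e-\rho_{i+1}|\nabla u|<\kappa_{i+1}$
at $x$, so $f_\xi(x)=1$. A fixed fraction of $\Xi_x$ has distance at least
$h/8$ from any given proper subspace. Choosing the vectors successively, we
find that $|\det(\xi_1,\dots,\xi_n)|\ge(h/8)^n$ on a subset of $\Xi_x^n$ of
measure at least $ch^{n^2}$. So the integrated left side is at least
$ch^{n^2+n/(n-1)}|S_{i+1}|$. This proves \eqref{eq:DG}.

\medskip\noindent\emph{Step 4: conclusion.} At a point where
$|X|\ge1-\sigma/2$ and $\nu\cdot e\ge1-\sigma^2/2$,
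\[
 u_e-\rho_0|\nabla u|\ge\sigma(1-\sigma/2)^{1+1/\eps}
 \ge\sigma(1-\sigma/2)^{2/\eps}\ge\kappa_0 .
\]
Thus $S_0\subset\{|X-e|\ge c\}$ and $|S_0|\le C\delta$. If
$\delta=\delta(n,\sigma)$ is small, \eqref{eq:DG} implies $|S_i|\to0$. The
open set $S_\infty\subset\bigcap_iS_i$ is then empty. So in $B_{1/2}$
\[
 u_e-\rho_\infty|\nabla u|\ge\sigma\rho_\infty^{1/\eps}.
\]
This gives $\nu\cdot e>\rho_\infty$ and
$(1+\sigma)|\nabla u|\ge\rho_\infty^{1/\eps}$, whence
$\rho_\infty/(1+\sigma)\le|X|\le1$. Since $\rho_\infty=1-\sigma-\sigma^2$,
we obtain $|X-e|\le\omega$ by choosing $\sigma=\sigma(\omega)$ small. \qed

\section{Quasiminimal sets}

We write $P(E;B)$ for the perimeter of $E$ in $B$. Sets are identified up
to null sets, and $E_j\to E$ means convergence of the characteristic
functions in $L^1_{\rm loc}$. Put
\[
 \spt E=\{x:|E\cap B_r(x)|>0\text{ for all }r>0\},\qquad
 \partial E=\spt E\cap\spt(\R^n\setminus E).
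\]
For $1\le\lambda\le2$, a set $E\subset\R^n$ of locally finite perimeter is
\emph{$\lambda$-quasiminimal} if $P(E;B)\le\lambda P(F;B)$ for every open
ball $B$ and every $F$ with $E\sd F\Subset B$. In this section constants
depend only on $n$. We use four standard facts; see \cite{Gi,Ma}.

\begin{enumerate}
\item[(G1)] \emph{Density.} If $E$ is $\lambda$-quasiminimal, then
$P(E;B_r(x))\le Cr^{n-1}$ for all $x$, and $|E\cap B_r(x)|\ge cr^n$ for
$x\in\spt E$. The same holds for the complement. This follows by comparison
with $E\setminus B_\rho(x)$ and the isoperimetric inequality.

\item[(G2)] \emph{Compactness.} Let $R_j\to\infty$,
$\lambda_j\to\lambda\in[1,2]$ and $o_j\to0$. Suppose that $E_j$ has locally
finite perimeter in $B_{R_j}$, and that
$P(E_j;B)\le\lambda_jP(F;B)+o_j$ for all balls $B\Subset B_{R_j}$ and all
$F$ with $E_j\sd F\Subset B$. Then a subsequence converges to a
$\lambda$-quasiminimal set $E$.

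Indeed, comparison with $E_j\setminus B_\rho$ gives local perimeter bounds
and hence a limit $E$. If $E\sd F\Subset B_r(x)$, compare $E_j$ with
$(F\cap B_\rho(x))\cup(E_j\setminus B_\rho(x))$ in balls decreasing to
$\overline B_\rho(x)$. For almost every $\rho<r$ close to $r$, the
contribution of $\partial B_\rho(x)$ tends to zero along a subsequence. Use
lower semicontinuity and let $\rho\uparrow r$.

\item[(G3)] \emph{Simons' theorem.} If $n\le7$, a $1$-quasiminimal set is
$\emptyset$, $\R^n$, or a half-space \cite{Si}, \cite[Chapter 17]{Gi}.

\item[(G4)] \emph{Regularity} \cite[Part III]{Ma}. There is $b_0>0$ with
the following property. Let $b\le b_0$ and $|t|\le1/8$. Suppose that
$|(F\sd\{x_n>t\})\cap B_1|\le b$, and that
$P(F;B_1)\le P(G;B_1)+b|F\sd G|$ whenever $F\sd G\Subset B_1$. Then in the
cylinder $\{|x'|<1/4,\ |x_n|<1/4\}$ the set $F$ is $\{x_n>t+w(x')\}$, where
$\|w\|_{C^{1,1/4}}\le1/16$ and
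$|\diver(\nabla w/\sqrt{1+|\nabla w|^2})|\le b$ weakly.
\end{enumerate}

In (G4) we have $\|w\|_{L^1}\le b$. Interior estimates for linear equations
with H\"older coefficients \cite[Chapter 8]{GT} therefore give
$\|w\|_{C^{1,1/4}(\{|x'|<1/8\})}\le Cb$. If $H'$ is the half-space above
the tangent plane at $x'=0$, then
\begin{equation}\label{eq:improve}
 |(F\sd H')\cap B_\tau|\le Cb\,\tau^{n+1/4}\qquad(0<\tau\le1/8).
\end{equation}

The next lemma is a Harnack inequality for the height of a quasiminimal
boundary. The exact power $\sqrt\delta$ will be needed.

\begin{lemma}\label{lem:harnack}
Let $n\le7$. There are $\delta_0>0$ and $C$ such that, if
$0<\delta\le\delta_0$ and $E\subset\{x_n>0\}$ is
$(1+\delta)$-quasiminimal, then
\[
 \dist(0,\spt E)\le2y_n+C\sqrt\delta\,|y|\qquad\text{for every }y\in\spt E .
\]
\end{lemma}

\begin{proof}
We may assume that $E$ is not null.

\emph{Step 1: flatness in measure.} Let
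\[
 \beta=\sup_{x\in\partial E,\ r>0}\ \inf_H\ r^{-n}|(E\sd H)\cap B_r(x)|,
\]
where $H$ ranges over half-spaces. By scaling and (G1)--(G3), $\beta\to0$
as $\delta\to0$, uniformly in $E$. We claim that $\beta\le C\sqrt\delta$.

Take any ball centered on $\partial E$ and rescale it to $B_1$. Choose $H$
with $|(E\sd H)\cap B_1|\le\beta+\sqrt\delta$. By (G1),
$\dist(0,\partial H)\le1/8$ if $\delta_0$ is small. Let $F$ minimize
$P(F;B_2)+\sqrt\delta\,|F\sd E|$ among sets with $F\sd E\subset B_1$. Then
\[
 P(F;B_2)+\sqrt\delta\,|F\sd E|\le P(E;B_2)\le(1+\delta)P(F;B_2),
\]
so $|F\sd E|\le\sqrt\delta\,P(E;B_2)\le C\sqrt\delta$. After a rotation,
$F$ satisfies the hypotheses of (G4) with $b=\beta+C\sqrt\delta$. Apply
\eqref{eq:improve}, replace $F$ by $E$, and take the supremum over all
balls. This gives
\[
 \beta\le C\tau^{1/4}\beta+C\tau^{-n}\sqrt\delta .
\]
A small fixed $\tau$ proves the claim.

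\emph{Step 2: uniform flatness.} For $x\in\partial E$ and $r>0$ choose an
affine function $\ell_{x,r}$ with $|\nabla\ell_{x,r}|=1$ and
\begin{equation}\label{eq:L1}
 |(E\sd\{\ell_{x,r}>0\})\cap B_r(x)|\le C\sqrt\delta\,r^n .
\end{equation}
By (G1), $|\ell_{x,r}(x)|\le r/2$. We use an elementary fact. Let
$\ell,\ell'$ be affine with unit gradients and $|\ell(x)|\le r/2$. If their
positivity sets differ in $B_r(x)$ by measure at most $br^n$, with $b$
small, then $|\ell-\ell'|\le Cbr$ in $B_r(x)$. To see this, write one zero
set as the graph of an affine function over the other.

For $x\in\partial E$ and $z\in\partial E\cap B_{r/2}(x)$ this fact gives
\[
 |\ell_{z,r/2}(z)-\ell_{x,r}(z)|\le C\sqrt\delta\,r .
\]
Taking $z=x$ and summing over dyadic radii yields
$|\ell_{x,r}(x)|\le C\sqrt\delta\,r$. Using the inequality once more, we
get
\[
 |\ell_{x,r}|\le C_1\sqrt\delta\,r\qquad\text{on }\partial E\cap B_{r/2}(x).
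\]
The convex open set
$U_{x,r}=B_{r/2}(x)\cap\{\ell_{x,r}>C_1\sqrt\delta\,r\}$ therefore misses
$\partial E$. It has measure at least $cr^n$, so \eqref{eq:L1} forces
$U_{x,r}\subset E$.

\emph{Step 3.} Moving $y$ vertically downwards, we may assume that
$y\in\partial E$; this increases neither $y_n$ nor $|y|$. We may also
assume $y\ne0$. Put $r=8|y|$, $\ell=\ell_{y,r}$ and $h=C_1\sqrt\delta\,r$.
The point $(2y',0)$ lies in $B_{r/2}(y)$ but not in
$U_{y,r}\subset\{x_n>0\}$. Hence $\ell(2y',0)\le h$, and
\[
 \ell(0)=2\ell(y)-\ell(2y)\ge-3h-2y_n .
\]
The point $q=(5h+2y_n)\nabla\ell$ satisfies $\ell(q)>h$. For small
$\delta_0$ it lies in $B_{r/2}(y)$. Thus $q\in U_{y,r}\subset\spt E$.
\end{proof}

\section{Rigidity as $p\to1$}

\begin{proposition}\label{prop:rigid}
Let $n\le7$, $\eps_j=p_j-1\to0$ and $R_j\to\infty$. Let $u_j$ be
$p_j$-harmonic in $B_{R_j}$ with $|\nabla u_j|\le1$, and suppose that
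$\sup_{B_1}|X_j|\to1$. Then a subsequence of $X_j$ converges in
$L^2_{\rm loc}(\R^n)$ to a constant unit vector.
\end{proposition}

Throughout this section we fix such a sequence, with $u_j(0)=0$. Decreasing
$R_j$, we may assume that $\eps_jR_j^n\to0$. Passing to a subsequence, we
may assume that $X_j$ converges weakly-$*$ on bounded sets to a field
$X_\infty$. Then $\diver X_\infty=0$ and $|X_\infty|\le1$.

Lemma \ref{lem:sup} has the following consequence. If $t_j$ is bounded,
$\{u_j>t_j\}\to E$, and $K$ is compact and disjoint from $\spt E$, then
\begin{equation}\label{eq:small}
 \max_K(u_j-t_j)_+^{\eps_j}\to0 .
\end{equation}
The next two lemmas apply to any subsequence of $u_j$.

\begin{lemma}\label{lem:level}
{\rm(a)} Let $a_j<b_j$ and $(b_j-a_j)^{\eps_j}\to s\in[1/2,1]$. There are
$t_j\in(a_j,b_j)$ and an $s^{-1}$-quasiminimal set $E$ such that
$\{u_j>t_j\}\to E$ along a subsequence, and
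\begin{equation}\label{eq:flux}
 -\int_EX_\infty\cdot\nabla\varphi\ge s\int\varphi\,d|D\chi_E|
 \qquad\text{for }0\le\varphi\in C_c^\infty(\R^n).
\end{equation}
{\rm(b)} Let $c_j$ be bounded, let $K$ be compact, and suppose that
$\liminf_j\max_K(u_j-c_j)_+^{\eps_j}>s$. If {\rm(a)} is applied with
$a_j=c_j+s^{1/\eps_j}$ and $b_j=c_j+2s^{1/\eps_j}$, then $\spt E$ meets
$K$.
\end{lemma}

\begin{proof}
Let $Z_j=\{x\in B_{R_j}:|\nabla u_j|\le\eps_j(b_j-a_j)\}$. By the coarea
formula,
\[
 \int_{a_j}^{b_j}P(\{u_j>t\};Z_j)\,dt\le\eps_j(b_j-a_j)|B_{R_j}| .
\]
Also, for almost every $t$, the set $\{u_j>t\}$ has finite perimeter in
$B_{R_j}$ and its perimeter measure vanishes on the critical set. Choose
such a $t_j\in(a_j,b_j)$ for which $E_j=\{u_j>t_j\}$ satisfies
\[
 P(E_j;Z_j)\le o_j:=2\eps_j|B_{R_j}|\to0 .
\]
The inner normal of $E_j$ is $\nabla u_j/|\nabla u_j|$, so
$X_j\cdot D\chi_{E_j}=|X_j|\,|D\chi_{E_j}|$. Outside $Z_j$ we have
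\[
 |X_j|\ge s_j:=\eps_j^{\eps_j}(b_j-a_j)^{\eps_j}\to s .
\]
Let $F\sd E_j\Subset B\Subset B_{R_j}$. Since $X_j$ is continuous,
divergence free and bounded by $1$,
\[
 s_j\big(P(E_j;B)-o_j\big)\le\int_BX_j\cdot dD\chi_{E_j}
 =\int_BX_j\cdot dD\chi_F\le P(F;B).
\]
Now (G2) gives $E$. Similarly,
\[
 -\int_{E_j}X_j\cdot\nabla\varphi=\int\varphi X_j\cdot dD\chi_{E_j}
 \ge s_j\int\varphi\,d|D\chi_{E_j}|-s_jo_j\|\varphi\|_\infty ,
\]
and lower semicontinuity gives \eqref{eq:flux}.

If $\spt E$ missed $K$ in (b), then \eqref{eq:small} would give
$\max_K(u_j-c_j)\le3s^{1/\eps_j}$ for large $j$. This contradicts the
hypothesis.
\end{proof}

Call an open half-space $H$ a \emph{jump} if, along some subsequence, there
are $a_j<b_j$ with
\begin{equation}\label{eq:jump}
 (b_j-a_j)^{\eps_j}\to1,\qquad\{u_j\ge b_j\}\to H,\qquad
 \{u_j\le a_j\}\to\R^n\setminus H .
\end{equation}
Such levels are necessarily bounded. The opposite half-space is then a jump
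for $-u_j$. By Lemma \ref{lem:level}(a), every jump satisfies
\begin{equation}\label{eq:fullflux}
 -\int_HX_\infty\cdot\nabla\varphi\ge\int_{\partial H}\varphi
 \qquad\text{for }0\le\varphi\in C_c^\infty(\R^n).
\end{equation}

\begin{lemma}\label{lem:jump}
Let $c_j$ be bounded, let $K$ be compact, and let $B$ be a ball. Suppose
that
\[
 \liminf_j\max_K(u_j-c_j)_+^{\eps_j}\ge1,\qquad
 \liminf_j|B\cap\{u_j\le c_j\}|>0 .
\]
Then there is a jump $H$ such that $\overline H$ meets $K$ and
$H\cap\{u_j\le c_j\}\to\emptyset$ along a subsequence.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:level}(b) with $s=s_l=1-2^{-l}$, $l\ge1$, and pass to
a diagonal subsequence. We obtain levels $t_j^l>c_j$ and
$s_l^{-1}$-quasiminimal sets $E^l=\lim_j\{u_j>t_j^l\}$ whose supports meet
$K$. For fixed $l$, we have $t_j^l<t_j^{l+1}$ for large $j$, and
$(t_j^{l+1}-t_j^l)^{\eps_j}\to s_{l+1}$.

The sets $E^l$ therefore decrease to a set $H$, which is $1$-quasiminimal
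by (G2). By (G1), $\spt H$ meets $K$. The second hypothesis gives
$|B\setminus H|>0$. By (G3), $H$ is a half-space. If $j=j(l)$ increases
sufficiently fast, then $a_j=t_j^l$ and $b_j=t_j^{l+1}$ satisfy
\eqref{eq:jump}. The last assertion follows from $c_j<a_j$.
\end{proof}

The following lemma is the main step: each jump produces parallel jumps at
all distances.

\begin{lemma}\label{lem:step}
There is $C_0=C_0(n)$ such that, if $\{x_n>a\}$ is a jump and $d>0$, then
$\{x_n>a'\}$ is a jump for some $a'\in[a+d,a+C_0d]$.
\end{lemma}

\begin{proof}
Take $ae_n$ as the origin, and work along a subsequence satisfying
\eqref{eq:jump} with $H=\{x_n>0\}$. Put $c_j=\max_{\overline B_d}u_j$. Then
$c_j\ge b_j$ for large $j$.

Fix $R$ much larger than $d$, and let $m_j(\rho)$ be the maximum of $u_j$
on $\overline B_\rho(-Re_n)$. The ball $\overline B_{R-d}(-Re_n)$ lies in
$\{x_n<0\}$. By \eqref{eq:small}, $m_j(R-d)\le(a_j+b_j)/2$ for large $j$.
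On the other hand, $m_j(R+d)\ge c_j\ge b_j$. By (P3), with
$\eps=\eps_j$,
\begin{align*}
 m_j(R+2d)-c_j&\ge m_j(R+2d)-m_j(R+d)\\
 &\ge\frac{\Phi(R+2d)-\Phi(R+d)}{\Phi(R+d)-\Phi(R-d)}\cdot\frac{b_j-a_j}2
 \ge\Big(\frac{R-d}{R+2d}\Big)^{\frac{n-1}{\eps_j}}\frac{b_j-a_j}4 .
\end{align*}
With $K=\overline B_{R+2d}(-Re_n)$ it follows that
\[
 \liminf_j\max_K(u_j-c_j)_+^{\eps_j}\ge\Big(\frac{R-d}{R+2d}\Big)^{n-1}
 >s:=1-\frac{3nd}R .
\]

Lemma \ref{lem:level}(b) gives levels $t_j>c_j+s^{1/\eps_j}$ and a
subsequential limit $E$ of $\{u_j>t_j\}$. This set is
$(1+\delta)$-quasiminimal with $\delta=s^{-1}-1\le6nd/R$, and its support
contains a point $y\in K$. Since $t_j>b_j$, we have $E\subset\{x_n>0\}$.
Hence
\[
 0\le y_n\le2d,\qquad|y|^2\le(R+2d)^2-R^2\le8Rd .
\]
In particular $\sqrt\delta\,|y|\le C(n)d$. For large $R$, Lemma
\ref{lem:harnack} gives $\dist(0,\spt E)<C_0d$, with $C_0$ independent of
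$R$. So $\{u_j>t_j\}$ meets $B_{C_0d}$ for infinitely many $j$, and
\[
 \limsup_j\max_{\overline B_{C_0d}}(u_j-c_j)_+^{\eps_j}\ge1-\frac{3nd}R .
\]

The left side does not depend on $R$, so it is at least $1$. After passing
to a subsequence, Lemma \ref{lem:jump} applies with the compact set
$\overline B_{C_0d}$ and the ball $B_d$. It gives a jump whose closure
meets $\overline B_{C_0d}$. Since $\{u_j\le c_j\}$ contains $B_d$ and
$\{u_j\le a_j\}$, this jump is disjoint from $B_d$ and from $\{x_n<0\}$. It
is therefore $\{x_n>a'\}$ with $d\le a'\le C_0d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
By (P2) and $\eps_j^{\eps_j}\to1$, the hypothesis gives
$(\osc_{B_2}u_j)^{\eps_j}\to1$. Let $c_j$ be a median of $u_j$ in $B_2$.
Along a subsequence, Lemma \ref{lem:jump} applies with $K=\overline B_2$
and $B=B_2$, either to $(u_j,c_j)$ or to $(-u_j,-c_j)$. In both cases $u_j$
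has a jump. After a rotation, the set
\[
 A=\{a\in\R:\{x_n>a\}\text{ is a jump}\}
\]
is nonempty.

Apply Lemma \ref{lem:step} to $u_j$, and to $-u_j$ with $x_n$ reversed. For
every $a\in A$ and $d>0$, the set $A$ meets both $[a+d,a+C_0d]$ and
$[a-C_0d,a-d]$. Repeating this with a fixed small $d$ shows that $A$ is
dense. By continuity in $a$, \eqref{eq:fullflux} holds for $H=\{x_n>a\}$
and every $a\in\R$.

Multiply this inequality by $\psi(a)$, where $0\le\psi\in C_c^\infty(\R)$,
and integrate in $a$. With $\Psi(t)=\int_{-\infty}^t\psi$ and
$\diver X_\infty=0$, we obtain
\[
 \int\varphi\,\psi(x_n)\le-\int\Psi(x_n)X_\infty\cdot\nabla\varphi
 =\int\varphi\,\psi(x_n)\,X_\infty\cdot e_n .
\]
Thus $X_\infty\cdot e_n\ge1$, so $X_\infty=e_n$. Since
$|X_j-e_n|^2\le2-2X_j\cdot e_n$, the convergence is strong in
$L^2_{\rm loc}$.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}

\begin{proposition}\label{prop:alt}
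Let $2\le n\le7$. There is $\tau=\tau(n)\in(0,1/2)$ such that the following
holds for every $1<p\le2$. If $u$ is $p$-harmonic in $B_r(x)$ and
$M=\sup_{B_r(x)}|X|<\infty$, then
\[
 {\rm(a)}\ \sup_{B_{\tau r}(x)}|X|\le(1-\tau)M\qquad\text{or}\qquad
 {\rm(b)}\ \inf_{B_{\tau r}(x)}|X|\ge M/2>0 .
\]
\end{proposition}

\begin{proof}
Otherwise, after scaling, there are $\tau_j\to0$ and $p_j$-harmonic
functions $u_j$ in $B_{1/\tau_j}$ with
\[
 u_j(0)=0,\qquad|\nabla u_j|\le1,\qquad\sup_{B_1}|X_j|>1-\tau_j,\qquad
 \inf_{B_1}|X_j|<1/2 .
\]
We may assume that $p_j\to p\in[1,2]$. If $p>1$, then by (P1) a subsequence
converges in $C^1_{\rm loc}$ to an entire $p$-harmonic function with
bounded gradient. This function is affine, which contradicts the last two
inequalities. If $p=1$, Proposition \ref{prop:rigid} gives $X_j\to e$ in
$L^1(B_2)$ along a subsequence, with $|e|=1$. By Theorem \ref{thm:C} the
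convergence is uniform in $B_1$, again a contradiction.
\end{proof}

Define $\gamma>0$ by $\tau^\gamma=1-\tau$, and let $\alpha=\gamma/\eps$.
The remaining arguments are scaling arguments. Estimates of the form
\eqref{eq:pointwise}, with the classical H\"older exponent in place of
$\alpha$, appear in \cite{NT}. For $p>2$, it was observed in \cite{Oh} that
an exponent above $2/p$ yields \eqref{eq:BDW}.

\medskip\noindent\emph{Proof of {\rm(i)}.} Alternative (b) is impossible in
a ball centered at a critical point. Hence
$\sup_{B_{\tau^iR}}|X|\le\tau^{i\gamma}\sup_{B_R}|X|$ for all $i\ge0$.
Since $\tau^{-\gamma}\le2$, this gives (i).

\medskip\noindent\emph{Proof of {\rm(ii)}.} Let $x\in B_1$ and
$g=|\nabla u(x)|>0$. There is a first $i\ge0$ for which (a) fails in
$B_{\tau^i}(x)$. Then $g^\eps\le\tau^{i\gamma}$, so
$\rho=\tau^{i+1}\ge\tau g^{1/\alpha}$. By (b), the function
\[
 v(y)=\frac{u(x+\rho y)-u(x)}{\rho g}
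\]
satisfies $2^{-1/\eps}\le|\nabla v|\le2^{1/\eps}$ in $B_1$. By (P1) and
Schauder estimates, $|D^{m+1}v(0)|\le C(n,p,m)$. Thus
$|D^{m+1}u(x)|\le Cg\rho^{-m}\le Cg^{1-m/\alpha}$, which is
\eqref{eq:pointwise}.

We use an elementary extension fact. Suppose that a continuous function $f$
on a ball vanishes on a relatively closed set $Z$, is $C^1$ outside $Z$,
and that $Df$, extended by zero on $Z$, is continuous. Then $f\in C^1$ and
$Df=0$ on $Z$. Indeed, for $z\in Z$ and $y\notin Z$, integration along
$[z,y]$ from its last point in $Z$ gives $f(y)=o(|y-z|)$.

If $m<\alpha$, then by \eqref{eq:pointwise} this fact applies successively
to $\nabla u,D^2u,\dots,D^mu$, with $Z=\{\nabla u=0\}$. So
$u\in C^{m+1}(B_1)$. The general case follows by scaling.

\medskip\noindent\emph{Proof of {\rm(iii)}.} Let $u$ be entire and not
affine. Choose $x_0$ with $\nabla u(x_0)\ne0$, and put
$M(r)=\sup_{B_r(x_0)}|X|$. By (P1), $M(r)\to\infty$. So for large $r$
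alternative (b) fails at $x_0$, and $M(\tau r)\le\tau^\gamma M(r)$. Hence
$M(r)\ge cr^\gamma$ for large $r$. By (P2),
$\osc_{B_{2r}(x_0)}u\ge c'r^{1+\alpha}$ for large $r$, with $c'>0$.

\medskip\noindent\emph{Proof of {\rm(iv)}.} Here constants depend on $n$
and $p$. In the setting of (ii), outside the critical set,
\begin{equation}\label{eq:DV}
 |DV|\le C|\nabla u|^{\frac{p-2}2}|D^2u|
 \le C|\nabla u|^{\frac p2-\frac1\alpha}.
\end{equation}
The exponent is positive, so the extension fact gives $V\in C^1$.

For the decay estimate, rescale the ball to $B_1$. It suffices to prove
\begin{equation}\label{eq:lip}
 \sup_{B_{1/8}}|DV|\le C\,\cE(B_1),
\end{equation}
since the decay estimate is trivial for radii between $1/8$ and $1$. We may
assume that $u$ is nonconstant and, after multiplying it by a constant,
that $\cE(B_1)+|V_{B_1}|=1$. By (P1), $|\nabla u|\le C$ in $B_{1/2}$. The
rescaled estimate \eqref{eq:DV} gives $|DV|\le C$ in $B_{1/4}$. This proves
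\eqref{eq:lip} unless $\cE(B_1)$ is below a small constant of our choice.

In the remaining case, the Lipschitz bound and the smallness of $\cE(B_1)$
give $|V_{B_1}|\ge3/4$ and $|V-V_{B_1}|\le1/4$ in $B_{1/4}$. So
$|\nabla u|$ lies between two positive constants there. Let
$\zeta\in\R^n$ satisfy $|\zeta|^{(p-2)/2}\zeta=V_{B_1}$. Then
$|\nabla u-\zeta|\le C|V-V_{B_1}|$ in $B_{1/4}$. Each component $w$ of
$\nabla u-\zeta$ solves $\diver(\cA\nabla w)=0$ there. The coefficients are
uniformly elliptic and, by (P1), have bounded H\"older norm. Hence
\[
 \sup_{B_{1/8}}|D^2u|\le C\|\nabla u-\zeta\|_{L^2(B_{1/4})}\le C\,\cE(B_1),
\]
and \eqref{eq:lip} follows. \qed

\end{document}
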